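# Strong solutions of the Griffith problem with contact

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Griffith energy of a linearly elastic body, with a quadratic confinement term, when the lips of the crack may not interpenetrate. The crack of a local minimizer is shown to be essentially closed in every dimension, so that the problem has a strong solution. From dimension three on, the classical density lower bound is false, because thin rigid inclusions can slide and transport volume. A unilateral trace inequality is used to cut these inclusions. At small crack density they converge to a network of minimal cost, whose length is bounded by a universal constant.

## 1. Introduction

Weak minimizers of the Mumford–Shah functional have an essentially closed jump set [14]. For the Griffith energy [15] with a confinement term, this was proved in [11] in the plane and in [8] in every dimension. Dirichlet conditions and quasiminimizers were treated in [9] and [16]. All these works let the lips of the crack overlap. With non-interpenetration, phase-field approximation [7] and linearization [1] have been studied in the plane. Closedness is known for a related constrained problem on Stokes flows [5], again in the plane. To our knowledge, strong existence with contact has remained open.

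Here we prove it, in every dimension $n$, for the energy of [8]. We also show that the points of the closed crack at which the energy has zero $(n-1)$-dimensional density form a set of dimension at most one.

Our approach resembles the treatment of a periodic contact layer by Griso, Migunova and Orlik [17]. They extend the displacement across the cracks and separate off the rigid motions of the inclusions. These motions escape the elastic energy, but are controlled through the one-sided contact conditions and friction, and converge to measures. We make a similar decomposition for an unknown crack, using the extension of [6]. The selection of good and bad cubes follows [7, 8].

The new difficulty is that a small crack cannot simply be removed. It may be the wall of a thin sliding rod, and deleting part of the rod violates the contact condition. For $n\ge3$ the density lower bound used in [8, 9, 11, 14, 16] actually fails (Proposition 6.2). We replace it with a lower bound of high polynomial order and with the convergence of the rods to a branched transport network. Concave transport costs arise from thin tubes in other models as well [12, 18]. Dyadic irrigation trees, measures on paths and the exclusion of loops by concavity are borrowed from [3, 20]. The regularity theory of [3, 21] concerns prescribed sources and sinks. Ours are partly free, so we prove the required estimate directly.

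Section 2 states the problem. Section 3 contains the unilateral trace inequality and the constructions with rigid inclusions. Networks are studied in Section 4, and the convergence result is proved in Section 5. The main theorem follows in Section 6.

### 1.1. Notations

- $Q_r(x)=x+(-r,r)^n$, $Q_r=Q_r(0)$ and $\mathcal H=\mathcal H^{n-1}$. The outer normal is $\nu$, and $\|\cdot\|$ is the $L^2$ norm.
- $\mathbb V(U)=GSBD^2(U)\cap L^2(U;\mathbb R^n)$, see [13]. A field $u\in\mathbb V(U)$ has an approximate strain $e(u)\in L^2$, which vanishes a.e. on $\{u=0\}$, and a jump set $J_u$ with $\mathcal H(J_u)<\infty$. Its *opening* is the distribution
$$\operatorname{op}u=\operatorname{div}u-\operatorname{tr}e(u).$$
- $\mathbb C$ is a constant symmetric tensor, positive definite on symmetric matrices. We set
$$\mathbf A(u,v)=\int\big(\mathbb Ce(u):e(v)+u\cdot v\big),\qquad \mathbf N(u)=\mathbf A(u,u)+\mathcal H(J_u),\qquad \mathbf N_0(u)=\mathbf N(u)-\|u\|^2 .$$
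The localization to a set $B$ is $\mathbf N(u;B)$. Note that $\mathbf N^{1/2}$ is subadditive.
- $\alpha=\frac{2n-4}{2n-3}$, $\beta=\frac{2n-2}{2n-1}$ and $L=2n^2$.

## 2. Statement of the problem

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be bounded and open, and let $f\in L^\infty(\Omega;\mathbb R^n)$. Define
$$\mathbb K(\Omega)=\{u\in\mathbb V(\Omega):\operatorname{op}u\ge0\},\qquad \mathcal E(u,K)=\int_\Omega\big(\mathbb Ce(u):e(u)+|u-f|^2\big)+\mathcal H(K).$$
Other positive coefficients reduce to these by rescaling $u$, $f$ and $\mathbb C$.

**Problem $\mathcal P$.** Minimize $\mathcal E(u,J_u)$ over $\mathbb K(\Omega)$.

**Problem $\mathcal P'$.** Minimize $\mathcal E(u,K)$ over the pairs of finite energy such that $K$ is relatively closed in $\Omega$, $u\in C^1(\Omega\setminus K;\mathbb R^n)$ and $\operatorname{op}u\ge0$.

A *local minimizer* minimizes $\mathcal E(u,J_u)$ in $\mathbb K(\Omega)$ with respect to compactly supported perturbations.

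**Remark 2.1.** For $u\in SBD$ one has $\operatorname{op}u=[u]\cdot\nu_u\,\mathcal H\llcorner J_u$. So the constraint is Signorini's condition $[u]\cdot\nu_u\ge0$ wherever $u$ is locally bounded or the crack is a Lipschitz hypersurface. In general it is understood in the distributional sense, which is stable under the energy bounds. We impose no a priori $L^\infty$ bound, and the variant with such a bound [7] is not treated.

We use three known results.

**(K)** [6]. If $Q$ is a cube and $u\in GSBD^2(Q)$, there are $\omega\subset Q$ and $v\in H^1(Q;\mathbb R^n)$ with $v=u$ outside $\omega$ and
$$\mathcal H(\partial^*\omega)+|\omega|^{\frac{n-1}n}\le C(n)\mathcal H(J_u),\qquad\|e(v)\|\le C(n)\|e(u)\|.$$

**(C)** [10]. Let $\|e(u_k)\|+\mathcal H(J_{u_k})$ be bounded on a bounded open set $U$. Along a subsequence, $E=\{|u_k|\to\infty\}$ has finite perimeter, and there is $u\in GSBD^2(U)$ such that $u_k\to u$ a.e. and $e(u_k)\rightharpoonup e(u)$ in $L^2$ outside $E$. Moreover $\mathcal H(J_u\cup(U\cap\partial^*E))\le\liminf\mathcal H(J_{u_k})$.

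**(S)** [19]. Let $T$ be a compactly supported vector measure whose divergence is a finite measure. There is a finite measure $\pi$ on rectifiable arcs with $\int\mathcal H^1\llcorner\gamma\,d\pi\le|T|$, whose initial and final points are distributed as $(\operatorname{div}T)^+$ and $(\operatorname{div}T)^-$.

By (C), a sequence with bounded $\mathbf N$ has a subsequence converging in $L^1$ to a field of $\mathbb V$. The energies are lower semicontinuous and the openings converge. This justifies the infinite sums below. It also gives the following.

**Proposition 2.1.** *Problem $\mathcal P$ has a solution. This remains true if $u$ must agree with a given $u_0\in\mathbb K(\Omega)$ on a measurable set.*

## 3. Some inequalities related to the contact condition

**Lemma 3.1.** *Let $Z\in\mathbb V(\mathbb R^n)$ vanish outside $Q_R$. There is $Z_1\in H^1_0(Q_{2R};\mathbb R^n)$ with $\int|e(Z-Z_1)|\le C\mathbf N_0(Z)^{1/\beta}$. If $R\le1$, also $\int|Z-Z_1|\le C\mathbf N(Z)^{1/\beta}$.*

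*Proof.* Apply (K) in $Q_{2R}$. If $|\omega|\ge|Q_R|$, take $Z_1=0$. Otherwise $v$ vanishes on half of $Q_{2R}$, so $\|v\|\le CR\|e(Z)\|$ by Korn's inequality. Then take $Z_1=\zeta v$, with a cut-off function $\zeta$ equal to $1$ on $Q_R$. In both cases $Z-Z_1$ vanishes outside a set of volume at most $|\omega|$. Since $\frac1\beta=\frac12+\frac n{2(n-1)}$, the Cauchy–Schwarz inequality concludes. ∎

In the rest of Sections 3 and 4, $n\ge3$.

### 3.1. Transport of volume by rigid inclusions

A *port* of size $a$ and centre $x$ is a set $S=x+aOS^0$, where $O$ is orthogonal and $S^0$ is a convex $(n-1)$-polytope containing $0$. Unless otherwise stated, $S^0$ is the centred unit $(n-1)$-cube. Constants may depend on $S^0$. We write $\langle S\rangle=\mathcal H\llcorner S/\mathcal H(S)$.

**Lemma 3.2.** *Let $S,S'$ be ports with sizes $a\le a'$ and centres $x,x'$, and let $d\ge\max(a',|x-x'|)$. There is a piecewise constant field $Z$, called a connector, supported in $Q_{Cd}(x)$ and such that*
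$$\operatorname{div}Z=\langle S\rangle-\langle S'\rangle,\qquad\mathcal H(J_Z)\le Cd\,a'^{\,n-2},\qquad\|Z\|^2\le Cd\,a^{1-n}.$$

*Proof.* After triangulating and taking convex combinations, we may assume that $S=[p_1,\dots,p_n]$ and $S'=[p_1',\dots,p_n']$ are simplices. Put
$$S_i=[p_1',\dots,p_i',p_{i+1},\dots,p_n],\qquad\Delta_i=[p_1',\dots,p_i',p_i,\dots,p_n].$$
If $|\Delta_i|>0$, the field $(p_i'-p_i)\chi_{\Delta_i}/(n|\Delta_i|)$ has divergence $\langle S_{i-1}\rangle-\langle S_i\rangle$. We add these $n$ fields.

If the simplices are homothetic and their hyperplanes are at distance of order $d$, then $|\Delta_i|\ge cd\,a^{n-1}$ and $\mathcal H(\partial\Delta_i)\le Cd\,a'^{\,n-2}$. The estimates follow.

In general, use this case to move both simplices to copies of size $a$, centred at one point at distance of order $d$ from both hyperplanes. It remains to join these copies, and by scaling $a=1$. Pass through a generic third simplex, for which all the $\Delta_i$ are nondegenerate. The same choice works for nearby orientations, so the constants are uniform by compactness. ∎

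### 3.2. Unilateral trace inequality

Let $Q=Q_R$ with $R\le1$. Let $z\in\mathbb K(Q_{2R})$ vanish outside a set $\omega$ of finite perimeter, and set
$$\mu=\mathcal H\llcorner(J_z\cup\partial^*\omega)+(|e(z)|^2+|z|^2)\,dx .$$
We call $Q$ *regular* if $\mathcal H$-a.e. $x\in\partial Q$ is an $L^2$-Lebesgue point of $z$ with $\mu(Q_s(x))=O(s^n)$, and
$$\operatorname{div}(z\chi_Q)=\chi_Q\operatorname{div}z-z\cdot\nu\,\mathcal H\llcorner\partial Q .\tag{3.1}$$
In any dimension, almost every cube with a given centre is regular. We assume that $Q$ is regular and that
$$\mu(\{\operatorname{dist}(\cdot,\partial Q)<s\})\le A\rho^{n-2}s\qquad\text{for all }s>0,\tag{3.2}$$
where $\rho/R$ and $|\omega|/R^n$ are small in terms of $A$. Constants may depend on $A$. Put $F=\rho^{n-3/2}$. The dyadic subcubes of the faces of $Q$ are called *squares*.

**Proposition 3.1.** *There are a family $\mathcal Q$ of squares, with sides $s_q\le C\rho$, and affine functions $\ell_q$ with the following properties. Set $F_q=\int_q\ell_q\,d\mathcal H$ and $G_q=s_q^{n-1}\max_q|\ell_q|$. For each side $s$,*
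$$\#\{q:s_q=s\}\le C(\rho/s)^{n-2},\qquad\sum_{s_q=s}G_q^2\le C\rho^{n-2}s^{n-1},\qquad\sum_{s_q=s}G_q\le CF(s/\rho)^{1/2}.\tag{3.3}$$
*Moreover,*
$$\int_{\partial Q}\Big|z\cdot\nu-\sum_{\mathcal Q}\ell_q\chi_q\Big|\le C\rho F,\qquad\mathcal H(\partial Q\cap\{z\ne0\})\le C\rho^{n-1}.\tag{3.4}$$
*Finally, there are fields $Y^\pm$, supported within $C\rho$ of $\partial Q$, with $\mathbf N(Y^\pm)\le C\rho^{n-1}$ and*
$$\operatorname{op}(z\chi_Q+Y^+)\ge-\sum_{\mathcal Q}F_q\langle q\rangle,\qquad\operatorname{op}(z\chi_{Q^c}+Y^-)\ge\sum_{\mathcal Q}F_q\langle q\rangle.\tag{3.5}$$

*Proof.* *Step 1. Rigid motions.* For a square $q$ of side $s$, let $\hat q$ be its parent and $B_q$ the cube having $q$ as middle section. Call $q$ *bad* if $\mu(B_q)>\eta_0s^{n-1}$, where $\eta_0=\eta_0(n)$ is small. By (3.2), there are at most $C(\rho/s)^{n-2}$ bad squares of side $s$, and none if $s>C\rho$. Their total area is at most $C\rho^{n-1}$.

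Let $c_0=2^{-n-3}$. By the relative isoperimetric inequality, every other square is either *empty*, meaning $|\omega\cap B_q|\le c_0|B_q|$, or *full*, meaning $|B_q\setminus\omega|\le c_0|B_q|$. A full square has no empty child, and an empty square has no full child. The faces of $Q$ are empty, so every full square lies in a bad one.

Put $a_q=0$ if $q$ is bad or empty. If $q$ is full, (K) and Korn's inequality give a rigid motion $a_q$ and a set $\omega_q$ such that
$$|\omega_q|\le c_0|B_q|,\qquad\int_{B_q\setminus\omega_q}|z-a_q|^2\le Cs^2\int_{B_q}|e(z)|^2 .\tag{3.6}$$
This holds for empty squares too, with $\omega_q=\omega\cap B_q$. An affine map on a cube is controlled by its $L^2$ norm on any subset of half the volume. Hence $\max_{B_q}|a_q|^2\le Cs^{-n}\mu(B_q)$. By regularity, $a_q(x)\to z(x)$ as $q$ shrinks to $x$, for a.e. $x\in\partial Q$. Therefore
$$z=\sum_q(a_q-a_{\hat q})\chi_q\qquad\text{a.e. on }\partial Q,$$
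and $z=0$ on $\partial Q$ outside the bad squares.

Let $\mathcal Q$ consist of the squares which are bad or have a bad parent, and set $\ell_q=(a_q-a_{\hat q})\cdot\nu$. The first two bounds in (3.3) follow from (3.2). The third follows from them by Cauchy–Schwarz.

*Step 2. The remainder.* For $q\notin\mathcal Q$ let $\epsilon_q=\max_{B_q}|a_q-a_{\hat q}|$. It vanishes unless $q$ and $\hat q$ are full. By (3.6) and (3.2),
$$\sum_{s_q=s}\epsilon_q^2s^{n-2}\le C\rho^{n-2}s .$$
Let $\Psi=\sum\epsilon_q\varphi_q$, where $\varphi_q$ is a standard cut-off function equal to $1$ on $B_q$ and supported in $2B_q$. The terms of side $s$ have squared $H^1$ norm at most $C\rho^{n-2}s$ in total, and they occur only for $s\le C\rho$. Thus $\|\Psi\|_{H^1}^2\le C\rho^{n-1}$.

On $\partial Q$, the function $\Psi$ vanishes outside the doubled cubes of the bad squares, a set of area at most $C\rho^{n-1}$. Consequently
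$$\int_{\partial Q}\Psi\le C\sum_{s\le C\rho}(\rho^{n-1}\rho^{n-2}s^2)^{1/2}\le C\rho F .$$
Since $|z\cdot\nu-\sum\ell_q\chi_q|\le\Psi$, we get (3.4). The field $Y_0=-\Psi\chi_Q\,x/R$ satisfies $\operatorname{op}Y_0=\Psi\,\mathcal H\llcorner\partial Q$ and $\mathbf N(Y_0)\le C\rho^{n-1}$.

*Step 3. Rotating inclusions.* Take coordinates in which $q=(-\frac s2,\frac s2)^{n-1}\times\{0\}$. For $i<n$, restrict the rotation $x_i\mathbf e_n-x_n\mathbf e_i$ to the half-cylinder $B_q\cap\{x_i^2+x_n^2<s^2/4,\ x_n>0\}$. This field has zero strain and divergence $x_i\,\mathcal H\llcorner q$. A combination of such fields has opening $\ell_q\mathcal H\llcorner q-F_q\langle q\rangle$.

Let $Y_1$ be the sum of these combinations over $\mathcal Q$. By (3.3), the terms of side $s$ have $\mathbf N\le C\rho^{n-2}s$ in total, so $\mathbf N(Y_1)\le C\rho^{n-1}$. By (3.1), the fields $Y^\pm=Y_0\pm Y_1$ satisfy (3.5). ∎

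**Lemma 3.3.** *Let $\mathcal Q'\subset\mathcal Q$ consist of squares centred in $Q_d(x_0)$, where $d\ge C\rho$. Put $G=\sum_{\mathcal Q'}G_q$, and let $S$ be a port of size $\rho$ centred at $x_0$. For $0<\varepsilon\le1$ there is $Z$, supported in $Q_{C(n)d}(x_0)$, with $e(Z)=0$, $\operatorname{div}Z=\sum_{\mathcal Q'}F_q(\langle q\rangle-\langle S\rangle)$ and*
$$\mathcal H(J_Z)\le C(\varepsilon\,dG^\alpha+\rho^{n-1}),\qquad\|Z\|^2\le C\varepsilon^{1-n}(dG^\alpha+\rho^{n-1}).$$

*Proof.* Subdivide dyadically a cube centred at $x_0$ whose side lies in $[2d,4d]$ and is $2R$ times a power of $2$. Assign $q$ to the subcube of side $s_q$ containing its centre. For a subcube $I$ of side $s$, let $F_I$ and $G_I$ be the sums of $F_q$ and $G_q$ over the squares assigned to $I$ or to its descendants. If $G_I>0$, place at its centre a port $S_I$ of size $\varepsilon\min(s,G_I^{2/(2n-3)})$.

Use connectors to join each $q$ to the port of its cube with weight $F_q$, each $S_I$ to the port of the parent with weight $F_I$, and the top port to $S$. Their sum $Z$ has the required divergence. The last connector contributes only to the terms in $\rho^{n-1}$.

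At most $C(d/s)^{n-1}$ cubes of side $s$ meet $\partial Q$, and $(n-1)(1-\alpha)\le\frac23$. Hölder's inequality gives
$$s\sum_IG_I^\alpha\le C(s/d)^{1/3}dG^\alpha .$$
By (3.3), the squares of side $s'\le s$ contribute at most $C\rho^{(n-2)/2}\min(s^{n-1},\rho^{n-2}s')^{1/2}$ to $(\sum_IG_I^2)^{1/2}$. Summing over $s'$, we find
$$s^{2-n}\sum_IG_I^2\le C\rho^{n-2}s\log^2(2+\rho/s).$$
The minimum defining $S_I$ equals $s$ only if $s\le C\rho$. By Lemma 3.2 and bounded overlap, the connectors of level $s$ have jump area and squared norm at most
$$C\varepsilon(s/d)^{1/3}dG^\alpha+C\rho^{n-2}s,\qquad C\varepsilon^{1-n}\big((s/d)^{1/3}dG^\alpha+\rho^{n-2}s\log^2(2+\rho/s)\big),$$
where the terms in $\rho$ occur only for $s\le C\rho$. Add the areas, and add the norms. ∎

### 3.3. The cost of rods and sinks

Let $\varpi$ be the volume of the unit ball of $\mathbb R^{n-1}$. Define $c_*>0$ by
$$\min_{a>0}\Big((n-1)\varpi a^{n-2}+\frac{\Phi^2}{\varpi a^{n-1}}\Big)=c_*\Phi^\alpha\qquad(\Phi>0).\tag{3.7}$$
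This is the cost per unit length of the best round rod carrying the flux $\Phi$.

An oriented Lipschitz curve defines a vector measure $[\gamma]$, with $\operatorname{div}[\gamma]=\delta_{\rm start}-\delta_{\rm end}$. For a rectifiable vector measure with $|T|=\theta\mathcal H^1$, put $\mathbf M(T)=\int\theta^\alpha d\mathcal H^1$. This quantity is subadditive. Given $r,\rho>0$, we denote by $S_y$ the horizontal port of size $\rho$ centred at $ry$.

**Lemma 3.4.** *Fix $\varepsilon>0$, $A>0$ and a finite graph with straight edges. Let $P$ be a combination of its edges with weights bounded by $A$. For small $\rho/r$ there is $Z$, supported within $C\rho$ of the graph dilated by $r$, with $e(Z)=0$ and*
$$\operatorname{div}Z=F\sum_y\operatorname{div}P\{y\}\langle S_y\rangle,\qquad\mathbf N(Z)\le(c_*+\varepsilon)\rho^{n-2}r\,\mathbf M(P)+C\rho^{n-1}.$$

*Proof.* We may assume that edges meet only at endpoints. Along an edge of weight $\theta$, place a prism whose section is a polytope close to the optimal ball in (3.7) for $\Phi=|\theta|F$. Give it the constant axial displacement of flux $\theta F$, and join its ends to the ports $S_y$. Each connector and each overlap costs $O(\rho^{n-1})$. ∎

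The constant $c_*$ cannot be improved.

**Lemma 3.5.** *Let $\Pi=\mathbb R^{n-1}\times(0,1)$. For $M,\varepsilon>0$ there is $\delta>0$ with the following property. Suppose that $z\in\mathbb V(\Pi)$ vanishes outside a bounded set $\omega$, that $\mathcal H(J_z)+\mathcal H(\Pi\cap\partial^*\omega)+\|z\|^2\le M$ and that $\|e(z)\|\le\delta$. Then*
$$c_*\int_0^1\Big(\int_{x_n=s}|z|\,d\mathcal H\Big)^\alpha ds\le\mathcal H(J_z)+\|z\|^2+\varepsilon .$$

*Proof.* Take counterexamples $z_k$ with $\delta_k\to0$. Some horizontal section of $\omega_k$ has perimeter at most $M$, and the areas of the sections vary by at most $M$. Thus $|\omega_k|\le C$.

Tile $\Pi$ by unit cubes and fix $\tau<1/2$. By the relative isoperimetric inequality, the cubes containing a volume less than $\tau$ of $\omega_k$ contain a volume at most $C\tau^{1/n}$ in all. They contribute at most $C\tau^{1/(2n)}$ to $\int|z_k|$. The other cubes are bounded in number. Along a subsequence, they stay at bounded distance from finitely many horizontal vectors $y_k^j$ whose mutual distances diverge.

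Apply (C) to $\delta_k^{-1}z_k(\cdot+y_k^j)$ on an exhaustion of $\Pi$. We get sets $E_j$ outside which $z_k(\cdot+y^j_k)\to0$ a.e. They have finite volume by Fatou's lemma. The weak $L^2$ limits $\phi_j$ of $|z_k(\cdot+y_k^j)|$ vanish outside $E_j$, and
$$\sum_j\big(\mathcal H(\Pi\cap\partial^*E_j)+\|\phi_j\|^2\big)\le\liminf\big(\mathcal H(J_{z_k})+\|z_k\|^2\big).$$
Apply the isoperimetric and Cauchy–Schwarz inequalities in each section. By (3.7), the left-hand side is at least $c_*\sum_j\int_0^1(\int_{x_n=s}\phi_j)^\alpha ds$. The functional $\phi\mapsto\int_0^1\phi^\alpha$ is subadditive and weakly upper semicontinuous on nonnegative functions. For small $\tau$ this gives a contradiction. ∎

Volume can also be absorbed by an opening crack. Define
$$k_*=\lim_{a\downarrow0}\ \inf\big\{\mathbf N_0(Z):\operatorname{op}Z\ge\langle S\rangle\text{ for some port }S\text{ of size}\le a\big\},\tag{3.8}$$
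where $Z\in\mathbb V(\mathbb R^n)$ has compact support. The scaling $Z\mapsto s^{1/2}Z(\cdot/s)$ multiplies the total opening by $s^{n-1/2}$ and $\mathbf N_0$ by $s^{n-1}=(s^{n-1/2})^\beta$.

**Lemma 3.6.** *One has $0<k_*<\infty$. Fix $\varepsilon,A>0$. For small $\rho$, a port $S$ of size $\rho$ and $0<\Phi\le AF$, there is a field $Z$, called a sink, supported within $C(\rho+\Phi^{2/(2n-1)})$ of $S$ and such that*
$$\operatorname{op}Z\ge\Phi\langle S\rangle,\qquad\mathbf N_0(Z)\le(k_*+\varepsilon)\Phi^\beta+C\rho^{n-1},\qquad\|Z\|^2\le\varepsilon\Phi^\beta+C\rho^{n-1}.$$

*Proof.* For $Z$ as in (3.8), Lemma 3.1 gives $1\le-\int\operatorname{tr}e(Z-Z_1)\le C\mathbf N_0(Z)^{1/\beta}$, so $k_*>0$. For finiteness, take $\varphi\mathbf e_n\chi_{\{x_n>0\}}$, with a cut-off function $\varphi$ equal to $1$ on the unit port, and add a connector to a port of size $a$.

Now take a nearly optimal field in (3.8) whose port has a small size $a$. Rescale it with $s=\Phi^{2/(2n-1)}$ and centre it at $S$. Its squared norm is $Cs^{n+1}$. Connect its port to $S$ with weight $\Phi$. This adds an area $C(n)\max(as,\rho)^{n-1}$ and a field of squared norm at most $C(s\rho^{n-2}+\rho^{n-1})$. Young's inequality concludes. ∎

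## 4. The network problem

Let $Q=Q_t$ with $t>1$. Consider $T=\sum_jg_j[\gamma_j]$, where $g_j>0$, $\sum g_j<\infty$ and the $\gamma_j$ are rectifiable arcs in $\overline Q$. Assume that $|T|=\theta\mathcal H^1$ with $\theta=\sum g_j\chi_{\gamma_j}$, and that $\mathbf M(T)<\infty$. A point $y\in Q$ is a *terminal* if $\operatorname{div}T\{y\}\ne0$.

**Proposition 4.1.** *Let $\kappa\ge0$. Suppose that the cost $\mathbf M(T)+\kappa\sum_{y\in Q}((\operatorname{div}T\{y\})^-)^\beta$ is finite. Suppose also that it cannot be decreased by adding a multiple of $[\Gamma]$, where $\Gamma\subset\overline Q$ is a Lipschitz curve which is closed or joins two terminals. Then, for every $\tau\in(0,1)$, the set $\operatorname{supp}T\cap\overline Q_{3/4}$ can be covered by $C(n)/\tau$ cubes $Q_\tau(y)$.*

*Proof.* *Step 1. Absence of loops.* Let $\Sigma_J=\gamma_1\cup\dots\cup\gamma_J$. Suppose it contains a Jordan curve, or an arc joining two terminals, and call it $\Gamma$. Since $\theta$ is bounded below on $\Gamma$, the cost of $T+s[\Gamma]$ is strictly concave near $s=0$. This contradicts minimality. Hence $\Sigma_J$ is a finite forest, with at most one terminal in each tree.

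*Step 2. Packing.* Call an arc *uniform* if $T$ has a constant orientation along it and $0<\operatorname{ess\,sup}\theta\le\frac32\operatorname{ess\,inf}\theta$ there. We claim that $k$ disjoint uniform arcs in $Q_1$ have total length at most $Ck^{(n-1)/n}$.

Take two disjoint uniform arcs of length $\ell$, with essential infima $\theta_1\le\theta_2$. Suppose that their initial points, and also their final points, are within $c\ell$ of each other. Divert the flux $\theta_1$ from the first arc to the second along two segments. The cost changes by at most
$$\ell\theta_1^\alpha\big[(2^\alpha-1)-\big((3/2)^\alpha-(1/2)^\alpha\big)+2c\big],$$
which is negative for small $c$ by strict concavity. Thus, for $\ell\le1$, there are at most $C\ell^{-n}$ disjoint uniform arcs of length $\ell$. Cutting the $k$ arcs into pieces of length $\ell$ bounds their total length by $k\ell+C\ell^{1-n}$. Choose $\ell=k^{-1/n}$.

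*Step 3. Counting.* For $\vartheta>0$ put $N_\vartheta(s)=\sum_{y\in\partial Q_s}\min(\theta(y)/\vartheta,1)$. We claim that, for a.e. $s<1$, the set $\{\theta\ge\vartheta\}\cap Q_s$ is covered, up to a null set, by at most $48N_\vartheta(s)$ disjoint uniform arcs in $Q_s$.

Choose $J$ with $\sum_{j>J}g_j\le\vartheta/32$ and let $T_J=\sum_{j\le J}g_j[\gamma_j]$. In $Q$, away from the terminals, $\operatorname{div}T_J$ has total variation at most $\vartheta/16$. For a.e. $s$, the set $\partial Q_s$ meets $\Sigma_J$ in finitely many points and in no vertex. Give each end $y\in\partial Q_s$ of the forest $\Sigma_J\cap Q_s$ the weight $\min(\theta(y)/\vartheta,1)$. The total weight is at most $2N_\vartheta(s)$.

Root each tree at its terminal, or anywhere if it has none. Let $W(y)$ be the weight of the ends beyond $y$. If $W(y)<1/8$, conservation of flux gives $\theta(y)<\vartheta$. The subforest $\{W\ge1/8\}$ has at most $16N_\vartheta(s)$ extremities, so it consists of at most $32N_\vartheta(s)$ unbranched arcs. The drops of $W$ along these arcs come from disjoint sets of ends. After at most $16N_\vartheta(s)$ further cuts, $W$ therefore drops by at most $1/8$ on each open piece.

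On each piece, the signed flux of $T$ oscillates by at most $\vartheta(\frac18+\frac1{16}+\frac1{32})<\vartheta/4$. The pieces which meet $\{\theta\ge\vartheta\}$ in positive length are thus uniform. This proves the claim.

*Step 4. Conclusion.* Let $V(s)=\int_{Q_s}\min(\theta/\vartheta,1)\,d\mathcal H^1$, which is finite. Since $N_{a\vartheta}\le N_\vartheta/a$ for $a\le1$, Steps 2 and 3 give
$$V(s)=\int_0^1\mathcal H^1(\{\theta\ge a\vartheta\}\cap Q_s)\,da\le CN_\vartheta(s)^{(n-1)/n}.$$
By the coarea inequality, $V'\ge N_\vartheta$ a.e. The nondecreasing function $V$ thus satisfies $V'\ge cV^{n/(n-1)}$, which forces $V(7/8)\le C(n)$. Hence $N_\vartheta(s)\le C(n)$ for some $s\in(\frac{13}{16},\frac78)$ to which Step 3 applies.

So $\{\theta\ge\vartheta\}\cap Q_{13/16}$ is essentially covered by $C$ arcs of total length $C$, uniformly in $\vartheta$. Any finite $\tau$-separated subset of $\operatorname{supp}T\cap\overline Q_{3/4}$ lies within $\tau/3$ of these arcs when $\vartheta$ is small. It therefore has at most $C/\tau$ points. ∎

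## 5. Convergence results

Let $n\ge2$ and let $u$ be a local minimizer. A *solution* in a cube is a field $h\in H^1$ such that $\mathbf A(h,\varphi)=\int f\cdot\varphi$ for all $\varphi\in H^1_0$. The field $u$ satisfies the same identity, because $\operatorname{op}\varphi=0$. Define the excess
$$\mathfrak m(x,r)=\inf\{\mathbf N(u-h;Q_r(x)):h\text{ is a solution in }Q_r(x)\}.$$
It is monotone with respect to inclusion of cubes. We fix $\Lambda=\Lambda(n)\ge8$ so large that the perturbations built below are supported in $Q_{\Lambda r/4}$.

**Theorem 5.1.** *Let $r_k\to0$, $Q_{\Lambda r_k}(x_k)\Subset\Omega$ and $m_k=\mathfrak m(x_k,\Lambda r_k)>0$. Assume that*
$$\text{(a)}\quad\mathbf N(u;Q_{\Lambda r_k}(x_k))=o(r_k^{n-1})\qquad\text{or}\qquad\text{(b)}\quad m_k\le r_k^L .$$
*There are solutions $h_k$ such that, along a subsequence, the measures $\lambda_k(B)=\mathbf N(u-h_k;x_k+r_kB)/m_k$ converge weakly-\* to a measure $\lambda$ with the following properties.*

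1. *For every $\tau\in(0,1)$, the set $\operatorname{supp}\lambda\cap\overline Q_{3/4}$ can be covered by $C(n)/\tau$ cubes $Q_\tau(y)$.*
2. *If (b) holds or $n=2$, then $\lambda(\overline Q_1)=0$.*

*Proof.* We translate $x_k$ to $0$, often omit the index $k$, and pass to subsequences freely.

*Step 1. Decomposition.* Comparison with the solution in $H^1_0$ gives $m\le C(\mathbf N(u;Q_{\Lambda r})+r^n)$. So $m=o(r^{n-1})$ in both cases.

Choose a solution $h^0$ with $\mathbf N(u-h^0;Q_{\Lambda r})\le2m$. Apply (K) to $u-h^0$ to obtain $\omega$ and $v^0$. Since $|\omega|=o(r^n)$, Korn's inequality gives $\mathbf N(v^0)\le Cm$. Let $v$ be the $\mathbf A$-orthogonal projection of $v^0$ on $H_0^1(Q_{\Lambda r})$. Then $h=h^0+v^0-v$ is a solution, and
$$w:=u-h=v+z,\qquad z=0\text{ outside }\omega,\qquad\operatorname{op}z\ge0 .$$
The measure $\mathcal H\llcorner(J_z\cup\partial^*\omega)+(|e(z)|^2+|z|^2+|e(v)|^2)dx$ has mass at most $Cm$. We transport it to $Q_\Lambda$, divide it by $m$ and denote its limit by $\mu$. We may also assume that $\lambda_k\to\lambda$.

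For $\varphi\in H^1_0$ we have $\mathbf A(v,\varphi)=-\mathbf A(z,\varphi)$. Take $\varphi=\varphi_0(\cdot/r)$ with $\varphi_0$ smooth, and use $|\omega|=o(r^n)$. It follows that any weak limit of $m^{-1/2}r^{n/2-1}v(r\,\cdot)$ in $H_0^1(Q_\Lambda)$ solves $\operatorname{div}\mathbb Ce(\cdot)=0$, and so vanishes. Hence
$$\|v\|^2=o(r^2m).\tag{5.1}$$

Apply interior elliptic estimates to $h$ minus its $L^2$ projection on rigid motions. They bound $|e(h)|+|h-f|$ on $Q_{\Lambda r/2}$ by a number $H$ with $H^2\le C(1+r^{-n}\mathbf N(u;Q_{\Lambda r}))$. In both cases $H^2m^{1/(n-1)}\to0$, that is, $Hm^{1/\beta}=o(m)$.

Let $Z$ be supported in $Q_{\Lambda r/4}$, with $\mathbf N(Z)\le Cm$. The equation for $h$ and Lemma 3.1 give $\mathbf A(h,Z)-\int f\cdot Z=o(m)$. By minimality of $u$,
$$\mathbf N(w)\le\mathbf N(w+Z)+o(m)\qquad\text{whenever }\operatorname{op}(w+Z)\ge0 .\tag{5.2}$$

*Step 2. Comparison.* We shall choose $Q=Q_t$, $1<t<2$, such that $\mu(\partial Q)=0$ and all the cubes $rQ$ are regular. Let $\zeta\in C_c^1(rQ)$ equal $1$ outside a boundary layer whose relative width tends to zero slowly. By (5.1), the field
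$$w_1=(1-\zeta)v+z\chi_{(rQ)^c}$$
satisfies $\mathbf N(w_1;rQ)=o(m)$.

Suppose $n=2$. By slicing, the radii $t$ for which $\omega\cap r\partial Q_t$ has positive length form a set of measure $o(1)$. Along a subsequence we may choose one $t$ outside all these sets. Then $w_1$ is admissible and has no jump on $r\partial Q$, so (5.2) gives $\lambda(Q)=0$.

From now on $n\ge3$. Put
$$\rho=(m/r)^{1/(n-2)},\qquad F=\rho^{n-3/2},\qquad\sigma_k=m^{1/\beta}/F\to\sigma\in[0,\infty].$$
Then $\rho=o(r)$, $rF^\alpha=m$, $\rho^{n-1}=o(m)$ and $\rho F=o(m^{1/\beta})$. Since $\sigma_k^{2(n-1)(n-2)}=r^{(2n-3)(n-1)}/m$, case (b) implies $\sigma=\infty$.

Given $y\in Q_2$, for a.e. $t\in(0,2)$ the cubes $rQ_t(y)$ satisfy (3.2) along a subsequence, with some fixed $A$. This follows from the one-dimensional maximal inequality and Fatou's lemma. Choose $Q$ in this way and apply Proposition 3.1 to $rQ$.

Let $Z$ be supported within $o(r)$ of $r\overline Q$, and $Z'$ in $Q_{\Lambda r/4}$. Assume that $\limsup\mathbf N(Z)/m\le a$ and $\limsup\mathbf N(Z')/m\le b\le1$. Then
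$$\operatorname{op}(Z+Z')+\sum F_q\langle q\rangle\ge0\quad\Longrightarrow\quad\lambda(Q)\le a+C\sqrt{b(1+a)} .\tag{5.3}$$
Indeed, $w_1+Y^-+Z+Z'$ is admissible in (5.2). Moreover $w_1$ has energy $o(m)$ within $o(r)$ of $r\overline Q$, by (3.4) and because $\mu(\partial Q)=0$.

Let $ry_q$ be the centre of $q$. Denote by $p$ and $\bar p$ the limits of $F^{-1}\sum F_q\delta_{y_q}$ and $F^{-1}\sum G_q\delta_{y_q}$. By (3.3), the squares of side at least $\varepsilon\rho$ are bounded in number, and the others carry a mass at most $C\varepsilon^{1/2}$. Thus $\bar p$ is atomic, and $|p|\le\bar p$.

Let $X_0\subset\partial Q$ be finite and nonempty, with $\bar p(\partial Q\setminus X_0)<\varepsilon$. Apply Lemma 3.3, with parameter $1$, to the squares in a sufficiently small neighbourhood of each point of $X_0$. Then apply it once to all the remaining squares. We obtain a field $Z'$ and measures $p_k^*$ on $X_0$ such that, for large $k$,
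$$\operatorname{op}Z'+\sum F_q\langle q\rangle=F\sum_{y\in X_0}p_k^*\{y\}\langle S_y\rangle,\qquad\mathbf N(Z')\le C\varepsilon^\alpha m,\qquad|p_k^*-p|(\partial Q)\le C\varepsilon .\tag{5.4}$$

If $\sigma=\infty$, attach a sink to each port with a negative coefficient. This costs $O(F^\beta+\rho^{n-1})=o(m)$, so (5.3) gives $\lambda(Q)=0$. Assertion 2 is proved, and we assume below that $\sigma<\infty$.

*Step 3. The atoms of $\lambda$.* Put $D_y=(\lambda\{y\}/k_*)^{1/\beta}$ and $d_k(B)=\operatorname{div}z(rB)/m^{1/\beta}$. We have $(\operatorname{div}z)^-\le C|e(z)|\chi_\omega$. The relative isoperimetric inequality then gives $\limsup d_k^-(Q')\le C\mu(\overline{Q'})^{1/\beta}$ for every cube $Q'$. Since $1/\beta>1$, fine subdivision shows that
$$d_k^-\llcorner Q\rightharpoonup\bar d,\qquad\bar d\le C\sum_{y\in Q}\mu\{y\}^{1/\beta}\delta_y .\tag{5.5}$$

Fix $y\in Q$ and $\varepsilon>0$. We claim that every subsequence has, for a.e. small $\delta$, a further subsequence along which
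$$d_k(Q_\delta(y))\ge-D_y-\varepsilon .\tag{5.6}$$
Apply Proposition 3.1 to $Q'=rQ_\delta(y)$, and call the resulting fluxes $F_q'$. Collect them at $S_y$ with a field $Z''$ from Lemma 3.3, with parameter $\varepsilon'$. Let $\zeta'$ be a cut-off function between $Q'$ and $rQ_{2\delta}(y)$. Let $a$ be the rigid motion given by Korn's inequality for $v$ in the shell between these cubes. The compactly supported field
$$Z=\zeta'(v-a)+z\chi_{Q'}+Y^++Z''$$
satisfies $\operatorname{op}Z\ge-(\sum F_q')\langle S_y\rangle$ and
$$\limsup\mathbf N_0(Z)/m\le\lambda(\overline Q_\delta(y))+C\mu(\overline Q_{2\delta}(y)\setminus Q_\delta(y))+C_\delta\,\varepsilon' .$$
By (3.1) and (3.4), $\sum F'_q=(d_k(Q_\delta(y))+o(1))m^{1/\beta}$. If this is below $-\frac\varepsilon2m^{1/\beta}$, rescale $Z$ to unit flux. The size of the rescaled port tends to zero, because $\rho^{n-1}=o(m)$. So (3.8) gives $\mathbf N_0(Z)\ge(k_*-o(1))|\sum F'_q|^\beta$. Letting $\varepsilon'\to0$ and taking $\delta$ small proves (5.6).

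Apply (5.6) around finitely many atoms of $\bar d$, and (5.5) elsewhere. This yields $\liminf d_k(Q)\ge-\sum_{y\in Q}D_y$. For the fluxes through $r\partial Q$ we therefore have
$$\Big(\sum F_q\Big)^-\le\Big(\sum_{y\in Q}D_y+o(1)\Big)m^{1/\beta}.\tag{5.7}$$

*Step 4. The paths of the inclusions.* Set $T_k(y)=r^{n-1}F^{-1}z(ry)\chi_Q(y)$. By (3.1) and (3.4),
$$\operatorname{div}T_k=\sigma_kd_k\llcorner Q-p_k ,$$
where $p_k\rightharpoonup p$ and every limit of $|p_k|$ is at most $\bar p$. This divergence has total mass zero and a bounded negative part, so it is bounded.

Let $\pi_k$ be given by (S). Regard an arc as a compact set with two marked points. For the Hausdorff distance, $\pi_k$ converges to a measure $\pi$ on triples $(\mathsf K,a,b)$, where $\mathsf K\subset\overline Q$ is a continuum containing $a$ and $b$. The distribution of $b$ is at most $\sigma\bar d+\bar p$. Let $X$ be the countable set of atoms of this last measure.

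Let $U\Subset Q_\Lambda$ be a ball or a cube, $\xi$ a unit vector and $M_0>0$. Then
$$c_*\limsup\int\min\Big(M_0,\int_{U\cap\{y\cdot\xi=s\}}|T_k|\,d\mathcal H\Big)^\alpha ds\le\lambda(\overline U).\tag{5.8}$$
To see this, take a cut-off function $\psi$ equal to $1$ on $U$ and set $\tilde z(x)=\rho^{1/2}\psi(\rho x/r)z(\rho x)$. We have $\|e(\tilde z)\|^2\le C\rho/r\to0$. The other quantities in Lemma 3.5 add up to $O(r/\rho)$ over the $O(r/\rho)$ unit layers orthogonal to $\xi$. At most $Cr/(M\rho)$ layers violate the bound $M$, and they contribute at most $CM_0^\alpha/M$ to (5.8). Apply Lemma 3.5 in the other layers, multiply by $\rho/r$ and use (5.1). Finally let $\varepsilon\to0$, $M\to\infty$ and $\operatorname{supp}\psi\downarrow\overline U$.

Let $\mathcal O$ be an open family of compact sets. Let $\phi(s)$ be the $\pi_k$-measure of the arcs in $\mathcal O$ which meet $U\cap\{y\cdot\xi=s\}$. By (S), $\phi$ is bounded a.e. by the inner integral in (5.8). Also $\phi^\alpha\ge\pi_k(\mathcal O)^{\alpha-1}\phi$. Suppose that, for every arc $\gamma\in\mathcal O$, the projection of $\gamma\cap U$ on $\mathbb R\xi$ has length at least $l$. Then
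$$c_*\,l\,\pi(\mathcal O)^\alpha\le\lambda(\overline U).\tag{5.9}$$
An arc which meets $Q_\delta(y)$ and leaves $\overline Q_{2\delta}(y)$ has, inside $Q_{2\delta}(y)$, a projection of length at least $\delta$ on some coordinate axis. The same argument, summed over the axes, gives
$$\delta\,\pi\big(\mathsf K\cap Q_\delta(y)\ne\emptyset,\ \mathsf K\not\subset\overline Q_{2\delta}(y)\big)^\alpha\le C\lambda(\overline Q_{2\delta}(y)).\tag{5.10}$$

*Step 5. Lower bound.* Enumerate the pairs $(a_j,b_j)\in X^2$, $a_j\ne b_j$, which have positive $\pi$-measure $g_j$. Let $\pi^j$ be the corresponding restrictions of $\pi$. Put $\theta_j(y)=\pi^j(\mathsf K\ni y)$ and $\theta=\sum\theta_j$.

Sum (5.10) over $y\in\delta\mathbb Z^n$. For small $\delta$ we get $\sum_y\delta\,\pi^j(\mathsf K\cap Q_\delta(y)\ne\emptyset)^\alpha\le C$. Hence the sets $\{\theta_j\ge\varepsilon\}$ have finite length. By Fatou's lemma and upper semicontinuity, for every compact set $E$,
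$$\int\mathcal H^1(\mathsf K\cap E)\,d\pi^j\le C\big(\max_E\theta_j\big)^{1-\alpha}.$$
Thus $\pi^j$-a.e. $\mathsf K$ has finite length and lies in $\Sigma=\{\theta>0\}$ up to a null set.

A continuum of finite length is rectifiable, and at almost every point its blow-ups converge to the approximate tangent line in the local Hausdorff sense (see [4]). By Fubini's theorem, $\Sigma$ is rectifiable. Moreover, for a.e. $y\in\Sigma$, almost every $\mathsf K\ni y$ has at $y$ the tangent line of $\Sigma$, say $y+\mathbb R\xi$.

For such a point $y$, let $B_\delta$ be the ball of centre $y$ and radius $\delta$. Let $\mathcal O$ be the open family of compact sets $\mathsf K$ satisfying three conditions:

- $\mathsf K\not\subset\overline B_\delta$;
- the points of $\mathsf K\cap\overline B_\delta$ are at distance less than $\varepsilon\delta$ from the tangent line;
- the points $y+s\xi$ with $|s|\le(1-\varepsilon)\delta$ are at distance less than $\varepsilon\delta$ from $\mathsf K$.

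If $\gamma\in\mathcal O$ is an arc, each component of $\gamma\cap B_\delta$ reaches $\partial B_\delta$. Its projection therefore misses at most one subinterval of $\{|s|<(1-\varepsilon)\delta\}$, of length at most $2\varepsilon\delta$. So (5.9) holds with $l=(2-4\varepsilon)\delta$. Letting $\delta\to0$ and then $\varepsilon\to0$, we find $\liminf\lambda(\overline B_\delta)/(2\delta)\ge c_*\theta(y)^\alpha$. By [2, Theorem 2.56],
$$\lambda\llcorner Q\ge c_*\theta^\alpha\mathcal H^1\llcorner\Sigma+k_*\sum_{y\in Q}D_y^\beta\,\delta_y .\tag{5.11}$$

*Step 6. Upper bound.* Choose the $\mathsf K_j$ at random, independently, with laws $\pi^j/g_j$. Put $\tilde\theta=\sum g_j\chi_{\mathsf K_j}$. By Jensen's inequality,
$$\mathbb E\int\tilde\theta^\alpha\,d\mathcal H^1\le\int\theta^\alpha\,d\mathcal H^1<\infty .\tag{5.12}$$
Fix a sample with $\int\tilde\theta^\alpha<\infty$. Take arcs $\gamma_j\subset\mathsf K_j$ from $a_j$ to $b_j$, and set $T=\sum g_j[\gamma_j]$.

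We have discarded only the paths which start outside $X$ or have $a=b$. Hence, at the points of $X$, $\operatorname{div}T$ is at least the limit of $\operatorname{div}T_k$. By (5.5) and (5.6),
$$\operatorname{div}T+p\ge0\ \text{ on }\partial Q,\qquad\operatorname{div}T\{y\}\ge-\sigma D_y\ \text{ for }y\in Q .\tag{5.13}$$
If $\sigma=0$, then $X\subset\partial Q$ and $T$ has no terminal.

Let $T'=T+s[\Gamma]$, with $s\in\mathbb R$ and $\Gamma$ as in Proposition 4.1. Define
$$\mathbf S(T')=k_*\sum_{y\in Q}\Big(\frac{(\operatorname{div}T'\{y\})^-}{\sigma}\Big)^\beta\ \text{ if }\sigma>0,\qquad\mathbf S(T')=k_*\Big(\sum_{y\in Q}D_y\Big)^\beta\ \text{ if }\sigma=0 .$$
We claim that
$$\lambda(Q)\le c_*\mathbf M(T')+\mathbf S(T').\tag{5.14}$$

Fix $\varepsilon>0$ and let $T'_J=\sum_{j\le J}g_j[\gamma_j]+s[\Gamma]$. By dominated convergence, $\mathbf M(T'-T_J')\to0$ and $\mathbf S(T'_J)\to\mathbf S(T')$. For the second limit we use $\sum_{b_j=y}g_j\le\sigma\bar d\{y\}$ in $Q$, together with (5.5). Take $J$ so large that both errors and $\sum_{j>J}g_j$ are less than $\varepsilon$.

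There is a finite combination $P$ of segments in $\overline Q$ with $\operatorname{div}P=\operatorname{div}T'_J$ and $\mathbf M(P)\le\mathbf M(T'_J)+\varepsilon$. Indeed, each of the finitely many curves is an integer combination of one finite family of disjoint $C^1$ arcs, up to an integral current of arbitrarily small mass. Replace the arcs by their chords, and each remainder by segments with the same boundary and no greater length. Then project on $\overline Q$.

Choose $X_0$ as in (5.4), containing the atoms of $\operatorname{div}P$ on $\partial Q$, and fix $y_0\in X_0$. By (5.13), the measure $\eta_k=p_k^*+\operatorname{div}P\llcorner\partial Q$ has a negative part of mass at most $C\varepsilon$. Hence there is a measure $\eta'_k$ on $X_0$, of total mass zero and variation at most $C\varepsilon$, such that
$$\eta_k+\eta_k'\ge-(\eta_k(\partial Q))^-\,\delta_{y_0}.$$
Write $\eta_k'=\operatorname{div}R_k$, where $R_k$ runs along the tree of centres of the dyadic subcubes of $Q$ meeting $X_0$. The tree is stopped at a side less than $1/\#X_0$ and completed by segments to $X_0$. This graph does not depend on $k$, and the Hölder estimate of Lemma 3.3 gives $\mathbf M(R_k)\le C\varepsilon^\alpha$.

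Realize $P+R_k$ by Lemma 3.4. Attach a sink of flux $F(\operatorname{div}P\{y\})^-$ at each $y\in Q$ where this number is positive, and a sink of flux $F(\eta_k(\partial Q))^-$ at $y_0$. If $\sigma>0$, the last sink costs at most $C(\varepsilon/\sigma)^\beta m+o(m)$. If $\sigma=0$, it is the only sink, and its flux is $(\sum F_q)^-$, which is bounded by (5.7).

The sinks have disjoint supports of diameter $o(r)$ and arbitrarily small relative $L^2$ norms, while the rods have no strain. The costs therefore add, up to errors which vanish with $\varepsilon$. Now (5.3) and (5.4) give (5.14).

*Step 7. Conclusion.* We have $\mathbf S(T)\le k_*\sum D_y^\beta$, by (5.13) if $\sigma>0$ and by subadditivity if $\sigma=0$. Combining (5.11) with (5.14) for $T'=T$, we get almost surely
$$\int\theta^\alpha\,d\mathcal H^1\le\mathbf M(T)\le\int\Big(\sum g_j\chi_{\gamma_j}\Big)^\alpha d\mathcal H^1\le\int\tilde\theta^\alpha\,d\mathcal H^1 .$$
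By (5.12) and strict concavity, these are almost surely equalities, and $\tilde\theta=\theta$ a.e. Fix such a sample. Then $|T|=\theta\mathcal H^1=\sum g_j\mathcal H^1\llcorner\gamma_j$. Equality holds in (5.11), in (5.14) for $T'=T$, and in $\mathbf S(T)\le k_*\sum D_y^\beta$.

Thus (5.14) shows that $T$ satisfies the hypotheses of Proposition 4.1. If $\sigma>0$, every atom of $\lambda$ in $Q$ is a terminal, and so belongs to $\operatorname{supp}T$. If $\sigma=0$, the equality $(\sum D_y)^\beta=\sum D_y^\beta$ leaves at most one atom. In both cases $Q\cap\operatorname{supp}\lambda$ is contained in $\operatorname{supp}T$, up to one point. Proposition 4.1 gives assertion 1. ∎

## 6. Main result

### 6.1. Decay of the excess

**Proposition 6.1.** *Let $u$ be a local minimizer, $0<\tau<1/(8\Lambda)$ and $\varepsilon>0$. There is $\eta>0$ such that the following holds whenever $r\le\eta$ and $Q_{\Lambda r}(x)\Subset\Omega$.*

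1. *If $\mathbf N(u;Q_{\Lambda r}(x))\le\eta r^{n-1}$, the points $y\in Q_{r/2}(x)$ with $\mathfrak m(y,\Lambda\tau r)>\varepsilon\,\mathfrak m(x,\Lambda r)$ can be covered by $C(n)/\tau$ cubes of side $2\tau r$.*
2. *If $\mathfrak m(x,\Lambda r)\le r^L$, then $\mathfrak m(x,r)\le\varepsilon\,\mathfrak m(x,\Lambda r)$. For $n=2$, this conclusion also holds under the hypothesis of assertion 1.*

*Proof.* Both assertions are trivial if $\mathfrak m(x,\Lambda r)=0$. Otherwise apply Theorem 5.1 to a sequence of counterexamples with $\eta\to0$. For assertion 2 the contradiction is immediate.

For assertion 1, let $U$ be the union of the open cubes covering $\operatorname{supp}\lambda\cap\overline Q_{3/4}$. Then $\lambda_k(\overline Q_{3/4}\setminus U)\le\varepsilon$ for large $k$. After rescaling, each exceptional point $y$ is therefore such that $Q_{\Lambda\tau}(y)$ meets $U$. These points can be covered by $C(n)/\tau$ cubes of side $2\tau$. ∎

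### 6.2. Existence of strong solutions

**Theorem 6.1.** *Let $n\ge2$, let $u$ be a local minimizer and put $K=\Omega\cap\overline{J_u}$. Then*
$$\mathcal H^{n-1}(K\setminus J_u)=0\qquad\text{and}\qquad u\in C^1(\Omega\setminus K;\mathbb R^n).$$
*The set $K_0=\{x\in K:\mathbf N(u;Q_r(x))=o(r^{n-1})\text{ as }r\to0\}$ has Hausdorff dimension at most $1$, and it is empty if $n=2$.*

*In particular, Problem $\mathcal P'$ has a solution, and its minimum equals that of Problem $\mathcal P$.*

*Proof.* *Step 1. A polynomial lower bound.* If $\mathcal H(J_u\cap Q')=0$ for a cube $Q'$, then $u\in H^1(Q')$ by (K). So $u$ is a solution in $Q'$. It is $C^1$ there by elliptic regularity, and $Q'$ does not meet $K$.

Suppose that $\mathfrak m(x,2\Lambda r)\le r^L$ for some small $r$. Then $\mathfrak m(y,\Lambda r)\le r^L$ for all $y\in Q_{\Lambda r}(x)$. Iterating assertion 2 of Proposition 6.1 with $\varepsilon=\Lambda^{-L}$ gives $\mathcal H(J_u\cap Q_s(y))\le Cs^L$ for $s\le r$. A rectifiable set has positive density at almost all of its points, so $\mathcal H(J_u\cap Q_{\Lambda r}(x))=0$. Consequently
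$$\mathfrak m(x,\Lambda r)>(r/2)^L\qquad\text{for }x\in K\text{ and all small }r.\tag{6.1}$$
If $n=2$ and $x\in K_0$, iterating assertion 2 with $\varepsilon=\Lambda^{-L-1}$ contradicts (6.1). So $K_0=\emptyset$ in the plane.

*Step 2. The dimension of $K_0$.* Fix $b\in(0,1)$ and $\tau<1/(8\Lambda)$ with $1/\tau\in\mathbb N$. Put $\varepsilon=\tau^{L/b}$. The set $K_0$ is a countable union of sets $E$ of the following kind: $E$ lies in a cube of side $r_0/4$, and both (6.1) and the hypotheses of assertion 1 hold for all $x\in E$ and $r\le r_0$.

Put $r_i=\tau^ir_0$ and subdivide this cube into nested grids of side $r_i/4$. In each cube $I$ of generation $i$ which meets $E$, choose $x_I\in E$ and set $m_I=\mathfrak m(x_I,\Lambda r_i)$. A child $I'$ of $I$ satisfies $m_{I'}\le m_I$. Call it *light* if $m_{I'}\le\varepsilon m_I$. There are at most $\tau^{-n}$ children, and by assertion 1 at most $C(n)/\tau$ of them are not light.

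By (6.1), $m_I\ge c\,\tau^{iL}$ in generation $i$. A chain of $i$ generations thus contains at most $bi+C'$ light steps, with $C'$ independent of $i$. The number of cubes of generation $i$ which meet $E$ is therefore at most
$$2^i\,(C(n)/\tau)^i\,\tau^{-n(bi+C')}.$$
It follows that
$$\dim K_0\le1+nb+\frac{\log(2C(n))}{\log(1/\tau)} .$$
Let $\tau\to0$ and $b\to0$.

*Step 3. Conclusion.* The measure $\mathbf N(u;\cdot)$ is the sum of $\mathcal H\llcorner J_u$ and an absolutely continuous measure. Its $(n-1)$-dimensional density vanishes at $\mathcal H$-a.e. point outside $J_u$ [2, Section 2.9]. Hence $\mathcal H(K\setminus J_u)\le\mathcal H(K_0)=0$.

Finally, let $(u',K')$ be admissible for $\mathcal P'$. By slicing, $u'\in\mathbb K(\Omega)$ with $J_{u'}\subset K'$, so $\mathcal E(u',K')\ge\min\mathcal P$. If $u$ is given by Proposition 2.1, the pair $(u,K)$ is admissible for $\mathcal P'$ and attains this value. ∎

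**Remark 6.1.** The regularity statements are local. They apply in the interior to the Dirichlet problems covered by Proposition 2.1.

### 6.3. Failure of the density lower bound

Without contact, $\mathcal H(J_u\cap Q_r(x))\ge cr^{n-1}$ for $x\in J_u$, $Q_r(x)\subset\Omega$ and $r\le r_0$, where $c$ and $r_0$ depend only on $n$, $\mathbb C$ and $\|f\|_\infty$ [8, 11]. With contact there are no such constants.

**Proposition 6.2.** *Let $n\ge3$, $f=0$ and $0<\varepsilon<1/4$. For all small $r$, there are a local minimizer $u$ in $\Omega=Q_{3r}\setminus\overline Q_r$ and a point $x\in J_u$ such that $Q_{r/2}(x)\subset\Omega$ and $\mathcal H(J_u)\le C(n)\varepsilon^{n-2}r^{n-1}$.*

*Proof.* Put $\rho=\varepsilon r$ and $\Omega'=Q_{4r}\setminus\overline Q_{r/2}$. Let $u_0=\rho^{-1/2}\mathbf e_n$ on the rod $(-\frac\rho2,\frac\rho2)^{n-1}\times(0,\infty)$, and $u_0=0$ elsewhere. Minimize the energy in $\mathbb K(\Omega')$ with $u=u_0$ outside $\Omega$. Then $\mathbf N(u)\le\mathbf N(u_0)\le C\rho^{n-2}r$.

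Suppose that $J_u$ does not meet $U=\{3r/2<|x|_\infty<5r/2\}$, so that $u\in H^1(U)$. Test the constraint with a function $\varphi$ of $|x|_\infty$ which rises from $0$ to $1$ in $(r/2,r)$ and returns to $0$ in $U$. This gives
$$\rho^{n-3/2}\le-\int_Uu\cdot\nabla\varphi-\int\varphi\operatorname{tr}e(u).$$
Rigid motions do not contribute to the first integral. By Korn's inequality, the right-hand side is at most $Cr^{n/2}\|e(u)\|$. Hence $\varepsilon^{n-1}\le Cr^2$, which is false for small $r$. Any point $x\in J_u\cap U$ has the required properties. ∎

## References

1. S. Almi, E. Davoli, M. Friedrich, Non-interpenetration conditions in the passage from nonlinear to linearized Griffith fracture, *J. Math. Pures Appl.* 175 (2023).
2. L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.
3. M. Bernot, V. Caselles, J.-M. Morel, *Optimal Transportation Networks*, Lecture Notes in Math. 1955, Springer, 2009.
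4. M. Bonnivard, A. Lemenant, F. Santambrogio, Approximation of length minimization problems among compact connected sets, *SIAM J. Math. Anal.* 47 (2015).
5. D. Bucur, A. Chambolle, A. Giacomini, M. Nahon, A free discontinuity approach to optimal profiles in Stokes flows, *Ann. Inst. H. Poincaré C* (2024).
6. F. Cagnetti, A. Chambolle, L. Scardia, Korn and Poincaré–Korn inequalities for functions with a small jump set, *Math. Ann.* 383 (2022).
7. A. Chambolle, S. Conti, G. Francfort, Approximation of a brittle fracture energy with a constraint of non-interpenetration, *Arch. Ration. Mech. Anal.* 228 (2018).
8. A. Chambolle, S. Conti, F. Iurlano, Approximation of functions with small jump sets and existence of strong minimizers of Griffith's energy, *J. Math. Pures Appl.* 128 (2019).
9. A. Chambolle, V. Crismale, Existence of strong solutions to the Dirichlet problem for the Griffith energy, *Calc. Var. PDE* 58 (2019).
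10. A. Chambolle, V. Crismale, Compactness and lower semicontinuity in $GSBD$, *J. Eur. Math. Soc.* 23 (2021).
11. S. Conti, M. Focardi, F. Iurlano, Existence of strong minimizers for the Griffith static fracture model in dimension two, *Ann. Inst. H. Poincaré C* 36 (2019).
12. S. Conti, M. Goldman, F. Otto, S. Serfaty, A branched transport limit of the Ginzburg–Landau functional, *J. Éc. polytech. Math.* 5 (2018).
13. G. Dal Maso, Generalised functions of bounded deformation, *J. Eur. Math. Soc.* 15 (2013).
14. E. De Giorgi, M. Carriero, A. Leaci, Existence theorem for a minimum problem with free discontinuity set, *Arch. Ration. Mech. Anal.* 108 (1989).
15. G. Francfort, J.-J. Marigo, Revisiting brittle fracture as an energy minimization problem, *J. Mech. Phys. Solids* 46 (1998).
16. M. Friedrich, C. Labourie, K. Stinson, Strong existence for free discontinuity problems in linear elasticity, arXiv:2402.09396.
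17. G. Griso, A. Migunova, J. Orlik, Homogenization via unfolding in periodic layer with contact, arXiv:1511.07744.
18. É. Oudet, F. Santambrogio, A Modica–Mortola approximation for branched transport and applications, *Arch. Ration. Mech. Anal.* 201 (2011).
19. S. K. Smirnov, Decomposition of solenoidal vector charges into elementary solenoids and the structure of normal one-dimensional currents, *St. Petersburg Math. J.* 5 (1994).
20. Q. Xia, Optimal paths related to transport problems, *Commun. Contemp. Math.* 5 (2003).
21. Q. Xia, Interior regularity of optimal transport paths, *Calc. Var. PDE* 20 (2004).
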